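\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb R}

\begin{document}
\title[Mean curvature flow and Hofer's metric]{Mean curvature flow and the $C^0$ lower semicontinuity of Hofer's metric on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Hofer's norm on the Hamiltonian group of a compact surface is lower semicontinuous under uniform convergence. This answers a question of Le Roux and shows that the norm is invariant under conjugation by area-preserving homeomorphisms. The proof deforms graphs of area-preserving maps by mean curvature flow. We show that this flow is Lipschitz in Hofer's metric and that it turns $C^0$ closeness to a smooth map into $C^1$ closeness. We also prove that all Hofer balls are contractible on closed surfaces of positive genus, which confirms a conjecture of Lalonde and Savelyev for these surfaces, and we give a proof of the simplicity conjecture that uses no Floer theory.
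\end{abstract}
\maketitle

\section{Introduction}
\label{section:introduction}

Let $(\Sigma,\omega)$ be a compact connected surface with an area form. A smooth family of functions $K^s$, $s\in[0,1]$, vanishing in a fixed neighborhood of $\partial\Sigma$ if the boundary is nonempty, generates a \emph{Hamiltonian path} of diffeomorphisms by
\[
\partial_s\varphi^s=X_{K^s}\circ\varphi^s,\qquad \omega(X_{K^s},\,\cdot\,)=-dK^s.
\]
The length of this path is $\int_0^1\osc K^s\,ds$, where $\osc=\max-\min$. The endpoints of the Hamiltonian paths starting at the identity form the group $\Ham(\Sigma)$. Hofer's norm $\|\varphi\|$ is the infimum of the lengths of such paths ending at $\varphi$, and
\[
d_{\mathrm H}(\varphi,\psi)=\|\psi\circ\varphi^{-1}\|
\]
is a bi-invariant metric \cites{Hof90,LM95}. We write
\[
d_0(\varphi,\psi)=\max_{x\in\Sigma}\operatorname{dist}(\varphi(x),\psi(x))
\]
for the uniform distance with respect to a Riemannian metric.

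Hofer's norm is not continuous with respect to $d_0$. On the disk, for instance, a twist supported in an arbitrarily small ball can have arbitrarily large norm. Le Roux \cite{LR10} asked whether the norm is lower semicontinuous, that is, whether a uniformly small perturbation can never reduce it by a definite amount. Our main theorem gives the answer.

\begin{theorem}
\label{theorem:main}
Let $(\Sigma,\omega)$ be a compact connected surface, with or without boundary. If $\varphi_k,\varphi\in\Ham(\Sigma)$ and $\varphi_k\to\varphi$ uniformly, then
\[
\|\varphi\|\le\liminf_{k\to\infty}\|\varphi_k\|.
\]
If $\Sigma$ is closed, then there are a constant $C$ independent of $\varphi$ and a constant $C_\varphi$ such that
\begin{equation}
\label{equation:rate}
\|\psi\|\ge\|\varphi\|-C\,d_0(\varphi,\psi)-C_\varphi\,d_0(\varphi,\psi)^2
\end{equation}
for all $\psi\in\Ham(\Sigma)$.
\end{theorem}

Several \emph{lower bounds} for Hofer's norm on surfaces are known to be $C^0$ continuous. They come from quasimorphisms \cite{EPP12}, from the spectral norm \cite{Sey13}, from periodic Floer homology \cites{CHS24a,CHS24b}, and from Lagrangian links \cites{CHMSS22,PS23}. These results show that a large Hofer norm can persist under uniformly small perturbations. They do not recover the norm of a general element, and to our knowledge Theorem~\ref{theorem:main} was not known for any surface.

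The question matters because the Hofer geometry of homeomorphisms is defined by approximation; see \cites{OM07,CHS24a,Buh23}. If a homeomorphism $\varphi$ is a uniform limit of elements of $\Ham(\Sigma)$, set
\begin{equation}
\label{equation:relaxed}
\|\varphi\|_0=\inf\Bigl\{\liminf_{k\to\infty}\|\varphi_k\|:\ \varphi_k\in\Ham(\Sigma),\ \varphi_k\to\varphi\text{ uniformly}\Bigr\}.
\end{equation}
Theorem~\ref{theorem:main} says that $\|\cdot\|_0$ is an extension of Hofer's norm. It has the following consequences.

\begin{corollary}
\label{corollary:topological}
Let $\varphi\in\Ham(\Sigma)$.
\begin{enumerate}[(i)]
\item If $\psi\in\Ham(\Sigma)$ is conjugate to $\varphi$ by an orientation- and area-preserving homeomorphism equal to the identity near $\partial\Sigma$, then $\|\psi\|=\|\varphi\|$.
\item If $\varphi$ is the time-one map of a continuous Hamiltonian isotopy in the sense of Oh and M\"uller \cite{OM07}, with generator $K^s$, then $\|\varphi\|\le\int_0^1\osc K^s\,ds$.
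\item A $d_{\mathrm H}$-Cauchy sequence that converges uniformly to $\varphi$ converges to $\varphi$ in $d_{\mathrm H}$.
\end{enumerate}
\end{corollary}

Part (i) is the analogue for Hofer's norm of the topological invariance of the Calabi homomorphism, due to Gambaudo and Ghys \cite{GG97}. Theorem~\ref{theorem:main} also implies the simplicity conjecture, which was first proved by Cristofaro-Gardiner, Humili\`ere, and Seyfaddini \cite{CHS24a}. The resulting proof uses no pseudoholomorphic curves.

\begin{corollary}[\cite{CHS24a}]
\label{corollary:simple}
The group of compactly supported area-preserving homeomorphisms of the open disk is not simple.
\end{corollary}

Our tool is the mean curvature flow of graphs of area-preserving maps. For closed surfaces of constant curvature, its long-time existence and convergence are due to Wang \cites{Wan01,Wan08} and Smoczyk \cite{Smo02}. Lee \cite{Lee26} extended these results to arbitrary metrics by coupling the flow with the normalized Ricci flow; see Theorem~\ref{theorem:flow}. A central aim of this line of work is to obtain information about symplectomorphism groups from a canonical deformation. The next theorem shows that the deformation controls their metric geometry.

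\begin{theorem}
\label{theorem:Lipschitz}
Let $f^0,f^1:\Sigma\to\tilde\Sigma$ be area-preserving diffeomorphisms between closed Riemannian surfaces of average scalar curvature $2\kappa$, and suppose that $f^1\circ(f^0)^{-1}$ is Hamiltonian. Then their evolutions under the coupled flow also differ by a Hamiltonian diffeomorphism, and
\[
d_{\mathrm H}(f^0_t,f^1_t)\le e^{\kappa t}\,d_{\mathrm H}(f^0,f^1)
\]
for all $t\ge0$. The left-hand side is computed with the area form at time $t$.
\end{theorem}

Lalonde and Savelyev \cite{LS14} conjectured that a sufficiently small Hofer ball is contractible. In the strong form of their conjecture, the contraction must take place inside the ball. Savelyev \cite{Sve16} proved variants for spaces of loops in the case of surfaces. When $\kappa\le0$, Theorem~\ref{theorem:Lipschitz} leads to the strong form for every radius.

\begin{theorem}
\label{theorem:balls}
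If $\Sigma$ is closed and has positive genus, then every open Hofer ball in $\Ham(\Sigma)$ is contractible in itself, both in the $C^\infty$ topology and in the topology of $d_{\mathrm H}$.
\end{theorem}

We do not obtain Theorem~\ref{theorem:balls} for the sphere. We also make no claim in higher dimensions, since the method requires a time of existence that is independent of the initial map.

Section~\ref{section:preliminaries} recalls the flow and the description of Hamiltonian paths by Lagrangian graphs. Theorem~\ref{theorem:Lipschitz} is proved in Section~\ref{section:Lipschitz}, and the gradient estimate in Section~\ref{section:gradient}. We combine them in Section~\ref{section:semicontinuity} to prove Theorem~\ref{theorem:main} and its corollaries. Section~\ref{section:balls} contains the proof of Theorem~\ref{theorem:balls}.

The idea is to flow an entire Hamiltonian path from the identity to $\varphi_k$ for a short time. We have no estimates for the intermediate maps, but the generating Hamiltonians solve a heat equation on their graphs, so the length of the path hardly increases. Meanwhile, the endpoint becomes $C^1$ close to $\varphi$. Using a flow to pass an inequality to a $C^0$ limit is the strategy of Bamler's proof \cite{Bam16} of Gromov's theorem on scalar curvature. The computation in Section~\ref{section:Lipschitz} is a form of the known variation formulas for Lagrangian submanifolds \cites{Oh90,Smo99}. The gradient estimate is a parabolic counterpart of Savin's theorem for the minimal surface system \cite{Sav18}, and we give a complete proof.

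{\it Conventions}. Area-preserving maps are orientation-preserving. Time in the flow is denoted by a subscript $t$, and the parameter along a Hamiltonian path by a superscript $s$. The letter $C$ denotes constants that may change from line to line. Unless a dependence is stated, they do not depend on the solution of the flow under consideration.

\section{Preliminaries}
\label{section:preliminaries}

\subsection{The flow}

Let $(\Sigma,g_0)$ and $(\tilde\Sigma,\tilde g_0)$ be closed connected oriented surfaces of average scalar curvature $2\kappa$. Let $g_t$ and $\tilde g_t$ solve the normalized Ricci flow $\partial_tg=\kappa g-\operatorname{Ric}$, and let $\omega_t$ and $\tilde\omega_t$ be their area forms. On $M=\Sigma\times\tilde\Sigma$, the metric $G_t=g_t\oplus\tilde g_t$ is K\"ahler with respect to a fixed complex structure $J$, and its K\"ahler form is $\omega'_t=\omega_t-\tilde\omega_t=G_t(J\,\cdot\,,\,\cdot\,)$. If $\rho=\operatorname{Ric}(J\,\cdot\,,\,\cdot\,)$ is the Ricci form, then
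\begin{equation}
\label{equation:KRF}
\partial_t\omega'=\kappa\omega'-\rho.
\end{equation}
A diffeomorphism is area-preserving exactly when its graph is Lagrangian.

\begin{theorem}[\cites{Wan01,Smo02,Wan08,Lee26}]
\label{theorem:flow}
Let $f_0:(\Sigma,g_0)\to(\tilde\Sigma,\tilde g_0)$ be an area-preserving diffeomorphism. The mean curvature flow $\Gamma_t\subset(M,G_t)$ of its graph exists for all $t\ge0$, and $\Gamma_t$ is the graph of an area-preserving diffeomorphism $f_t:(\Sigma,g_t)\to(\tilde\Sigma,\tilde g_t)$. As $t\to\infty$, the maps $f_t$ converge smoothly to an area-preserving diffeomorphism whose graph is minimal for the limiting metrics. If $\kappa\ge0$, this graph is totally geodesic.
\end{theorem}

The maps $f_t$ solve a strictly parabolic quasilinear system. Hence they depend smoothly on $f_0$ on every finite time interval. We parametrize $\Gamma_t$ by embeddings $F_t$ with $\partial_tF=H$, and $\Delta$ denotes the Laplacian of $\Gamma_t$.

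Outside Section~\ref{section:Lipschitz}, we only use the case in which $\tilde\Sigma=\Sigma$ and $g_0=\tilde g_0$ has constant curvature $\kappa$. By uniformization and Moser's theorem, every area form on a closed surface comes from such a metric. In this case the metrics are stationary, and we write $\Phi_t(f_0)=f_t$. The diagonal is totally geodesic, so $\Phi_t(\id)=\id$. For a smooth function $\zeta$ on $M$,
\begin{equation}
\label{equation:ambient}
(\partial_t-\Delta)\zeta=-\operatorname{tr}_{T\Gamma_t}\operatorname{Hess}\zeta.
\end{equation}
In particular, the left-hand side is bounded independently of $f_0$.

\subsection{Hamiltonian paths as families of graphs}

For a vector field $V$ along a Lagrangian surface $\Gamma$, put $\alpha_V=\omega'(V,\,\cdot\,)|_\Gamma$. This form depends only on the normal part of $V$. If $V$ is the variation field of a family of Lagrangian surfaces, then $\alpha_V$ is closed.

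Suppose that the surfaces are the graphs of maps $f^s$. Up to a tangential field, $V=(0,\partial_sf^s)$. It follows that $f^s$ is a Hamiltonian path generated by $K^s$ if and only if
\begin{equation}
\label{equation:generator}
\alpha_V=dK^s.
\end{equation}
Here $K^s$ is regarded as a function on the graph by means of the second projection.

For a closed surface $\Sigma$, fix a Weinstein chart identifying a neighborhood of the diagonal in $\Sigma\times\Sigma$ with a neighborhood of the zero section in $T^*\Sigma$. Let $\pi$ be the bundle projection. We choose the sign of the chart so that a family of graphs of closed forms $\beta^s$ has
\begin{equation}
\label{equation:HJ}
\alpha_V=\pi^*\partial_s\beta^s.
\end{equation}
A surface with boundary is always regarded as a domain in a closed surface, and its Hamiltonian diffeomorphisms are extended by the identity. The following fact is standard.

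\begin{lemma}
\label{lem:small}
There is a $C^1$ neighborhood $\mathcal U$ of the identity in $\Ham(\Sigma)$ with the following property. The graph of each $\psi\in\mathcal U$ is the graph of an exact form $dP$, and the graphs of $s\,dP$, $s\in[0,1]$, define a Hamiltonian path in $\Ham(\Sigma)$ from $\id$ to $\psi$. Moreover,
\[
\|\psi\|\le\osc P\le C\,d_0(\psi,\id).
\]
\end{lemma}

\begin{proof}
The graph of $\psi$ is the graph of a $C^1$ small closed form $\beta$ supported in the interior of $\Sigma$. The graphs of $s\beta$ define a symplectic isotopy with flux $\pm[\beta]\in H^1(\Sigma,\partial\Sigma;\R)$. Since $\psi$ is Hamiltonian, this class lies in the flux group, which is discrete for a surface; see \cite{MS17}, Chapter~10. Thus $\beta=dP$, with $P=0$ near $\partial\Sigma$. By \eqref{equation:generator} and \eqref{equation:HJ}, the path has length $\osc P$. Finally, $|dP|\le Cd_0(\psi,\id)$.
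\end{proof}

In particular, $C^1$ convergence in $\Ham(\Sigma)$ implies convergence in $d_{\mathrm H}$.

\section{The Lipschitz estimate in Hofer's metric}
\label{section:Lipschitz}

\begin{proposition}
\label{proposition:heat}
Let $f^s_0:\Sigma\to\tilde\Sigma$ be a Hamiltonian path of area-preserving diffeomorphisms, generated by $K^s$. For each $s$, let $h^s_t$ solve
\begin{equation}
\label{equation:heat}
(\partial_t-\Delta)h^s=\kappa h^s,\qquad h^s_0=K^s
\end{equation}
on the evolving graph $\Gamma^s_t$. Then, for every $t\ge0$, the path $s\mapsto f^s_t$ is Hamiltonian with respect to $\tilde\omega_t$ and is generated by $h^s_t$. Moreover,
\begin{equation}
\label{equation:max}
e^{\kappa t}\min K^s\le h^s_t\le e^{\kappa t}\max K^s.
\end{equation}
\end{proposition}

Theorem~\ref{theorem:Lipschitz} follows by integrating $\osc h^s_t\le e^{\kappa t}\osc K^s$ in $s$ and taking the infimum over all paths.

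\begin{proof}
Let $F(p,s,t)$ parametrize $\Gamma^s_t$ with $\partial_tF=H$. Put $V=\partial_sF=V^\top+V^\perp$. We pull all forms back to $\Sigma$.

First fix $t$. For a local orthonormal frame $e_1,e_2$ of $T\Gamma^s_t$, define a $1$-form on $\Sigma\times[0,1]$ by
\[
\mathcal A(Y)=\sum_jG(\overline\nabla_Ye_j,Je_j).
\]
The frame is a unitary frame of $F^*TM$, and $i\mathcal A$ is the connection form of its determinant line. Therefore,
\begin{equation}
\label{equation:curvature}
d\mathcal A=-F^*\rho.
\end{equation}
The cubic form $G(\overline\nabla_{e_i}e_j,Je_k)$ of a Lagrangian surface is symmetric, so $\mathcal A=-\alpha_H$ on $T\Sigma$. Since $\overline\nabla_{\partial_s}e_j-\overline\nabla_{e_j}V$ is tangential, we also have
\[
\mathcal A(\partial_s)=\sum_jG(\overline\nabla_{e_j}V,Je_j)
=-\operatorname{div}(JV^\perp)+\mathcal A(V^\top)
=d^*\alpha_V-\alpha_H(V^\top).
\]
Evaluating \eqref{equation:curvature} on $\partial_s$ and a vector tangent to $\Sigma$ gives
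\begin{equation}
\label{equation:s.variation}
\partial_s\alpha_H=-dd^*\alpha_V+d\bigl(\alpha_H(V^\top)\bigr)+\rho(V,\,\cdot\,).
\end{equation}

Now let $t$ vary. The exterior derivative of $F^*\omega'_t$ is $dt\wedge F^*(\partial_t\omega')$. Evaluate this identity on $\partial_t$, $\partial_s$, and a vector tangent to $\Sigma$. By \eqref{equation:KRF},
\begin{equation}
\label{equation:t.variation}
\partial_t\alpha_V-\partial_s\alpha_H+d\bigl(\omega'(H,V)\bigr)=\kappa\alpha_V-\rho(V,\,\cdot\,).
\end{equation}
The normal planes are Lagrangian, so $\omega'(H,V)=\alpha_H(V^\top)$. When we add \eqref{equation:s.variation} and \eqref{equation:t.variation}, the tangential terms and the Ricci terms cancel:
\begin{equation}
\label{equation:linearized}
\partial_t\alpha_V=-dd^*\alpha_V+\kappa\alpha_V.
\end{equation}

Since $\alpha_V$ is closed, \eqref{equation:linearized} is the Hodge heat equation with the additional term $\kappa\alpha_V$. The form $dh^s$ solves the same equation with the same initial value. Hence $\alpha_V=dh^s$, and the first assertion follows from \eqref{equation:generator}. The maximum principle for $e^{-\kappa t}h^s$ gives \eqref{equation:max}.
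\end{proof}

\begin{corollary}
\label{corollary:speed}
Let $\Sigma$ be closed with constant curvature $\kappa$. Then $\Phi_t$ maps $\Ham(\Sigma)$ to itself and is $e^{\kappa t}$-Lipschitz for $d_{\mathrm H}$. For each $\varphi\in\Ham(\Sigma)$, there is a constant $C_\varphi$ such that
\[
d_{\mathrm H}(\Phi_{t_1}\varphi,\Phi_{t_2}\varphi)\le C_\varphi\int_{t_1}^{t_2}e^{\kappa t}\,dt
\]
whenever $0\le t_1\le t_2$.
\end{corollary}

\begin{proof}
The first statement follows from Theorem~\ref{theorem:Lipschitz} and $\Phi_t(\id)=\id$. Since $\rho=\kappa\omega'$, equation \eqref{equation:s.variation} shows that $\partial_s\alpha_H$ is exact along a Hamiltonian path. As $\alpha_H=0$ on the diagonal, we have $\alpha_H=d\theta$ on the graph of $\varphi$ for some function $\theta$. Apply Proposition~\ref{proposition:heat}, or simply \eqref{equation:linearized}, to the time translates of the flow, for which $V=H$. We find that $t\mapsto\Phi_t\varphi$ is generated by the solution of \eqref{equation:heat} with initial value $\theta$. We may take $C_\varphi=\osc\theta$.
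\end{proof}

\section{A gradient estimate from uniform closeness}
\label{section:gradient}

Throughout this section, $\Sigma$ is closed and has constant curvature.

\begin{proposition}
\label{proposition:gradient}
Let $\varphi:\Sigma\to\Sigma$ be smooth, let $U\subset\Sigma$ be open, and let $Z\subset U$ be compact. There are constants $c,C>0$, depending only on $\Sigma,\varphi,U,Z$, with the following property. Let $f_0$ be an area-preserving diffeomorphism with $\operatorname{dist}(f_0,\varphi)\le\delta$ on $U$. If $t>0$ and $\delta/\sqrt t+\sqrt t\le c$, then $f_t=\Phi_t(f_0)$ satisfies
\[
\operatorname{dist}(f_t,\varphi)\le C(\delta+t),\qquad
|df_t-d\varphi|\le C\Bigl(\frac\delta{\sqrt t}+\sqrt t\Bigr)
\]
on $Z$. The differentials are compared by parallel transport.
\end{proposition}

No bound on $df_0$ or on the area of its graph is assumed. For this reason we cannot use regularity theorems based on Gaussian density. Following \cite{Sav18}, we use the fact that the flow is a single-valued graph. The proof takes up the rest of this section.

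\subsection{The uniform estimate}

\begin{lemma}
\label{lem:barrier}
With $\varphi,U,Z,f_0$ as above, $\operatorname{dist}(f_t,\varphi)\le C(\delta+t)$ on $Z$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Choose a smooth function $\varrho$ on $M$ that equals the squared distance to $\operatorname{graph}(\varphi)$ near this graph and is positive elsewhere. Then $\varrho(x,y)$ is comparable to $\operatorname{dist}(y,\varphi(x))^2$. Its Hessian is nonnegative along $\operatorname{graph}(\varphi)$, so $\operatorname{Hess}\varrho\ge-C\sqrt\varrho\,G$ on $M$. By \eqref{equation:ambient},
\[
(\partial_t-\Delta)\varrho\le C_0\sqrt\varrho.
\]
Choose a smooth function $\zeta\ge0$ of the first variable that vanishes on $Z$ and exceeds $\max\sqrt\varrho$ outside $U$. Like every smooth nonnegative function on a closed manifold, it satisfies $|d\zeta|^2\le C\zeta$. We may assume $\delta>0$. Put $B=C_1\delta+\zeta+C_1t$. If $C_1$ is large, then $\varrho<B^2$ on $\Gamma_0$, and
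\[
(\partial_t-\Delta)B^2\ge2B(C_1-C)-2|d\zeta|^2>C_0B.
\]
The maximum principle gives $\varrho<B^2$ on $\Gamma_t$ for all $t$.
\end{proof}

\subsection{Improvement of flatness}

Write $Q_r=B_r\times(-r^2,r^2)\subset\R^2\times\R$.

\begin{lemma}
\label{lem:flatness}
For every $\Lambda>0$, there are $\vartheta\in(0,\frac14]$ and $\epsilon_0,C>0$ such that the following holds for $\epsilon\le\epsilon_0$. Let $G$ be a metric on $B_{\Lambda+3}\subset\R^2\times\R^2$ that is Euclidean at the origin and has Christoffel symbols bounded by $\epsilon^2$. Let $w:Q_1\to\R^2$ be smooth, with $w(0,0)=0$, and suppose that its graph moves by mean curvature. If $A$ is a linear map with $|A|\le\Lambda$ and
\[
|w-Ax|\le\epsilon\quad\text{on }Q_1,
\]
then there is a linear map $A'$ with $|A'-A|\le C\epsilon$ and
\[
|w-A'x|\le\tfrac12\vartheta\epsilon\quad\text{on }Q_\vartheta.
\]
\end{lemma}

\begin{proof}
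Let $F=(x,w)$ and $\gamma_{ij}=G(F_i,F_j)$. Let $(b,b')\in\R^2\times\R^2$ be the contraction of the Christoffel symbols of $G$ with $\gamma^{ij}F_i\otimes F_j$. This is a trace over an orthonormal frame, so $|b|+|b'|\le C\epsilon^2$ regardless of the size of $Dw$. The flow equation says that $\partial_tF-\gamma^{ij}F_{ij}-(b,b')$ is tangent to the graph. Equivalently,
\begin{equation}
\label{equation:graph}
\mathcal Lw=b',\qquad\mathcal L=\partial_t-\gamma^{ij}\partial_i\partial_j+b^i\partial_i.
\end{equation}
The coefficients satisfy $0<(\gamma^{ij})\le CI$, but we have no lower ellipticity bound.

Consider a sequence of solutions $w_k$ as in the statement, with $\epsilon_k\to0$ and $A_k\to A$, and put
\[
u_k=\frac{w_k-A_kx}{\epsilon_k}.
\]
Then $|u_k|\le1$ and $|\mathcal L_ku_k|\le C\epsilon_k$. We claim that a subsequence converges locally uniformly to a solution of
\begin{equation}
\label{equation:limit}
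\partial_tu=\gamma_A^{ij}\partial_i\partial_ju,\qquad\gamma_A=I+A^TA.
\end{equation}
This claim implies the lemma. Indeed, a solution of \eqref{equation:limit} with $|u|\le1$ and $u(0,0)=0$ satisfies $|Du(0,0)|\le C$ and $|u-Du(0,0)x|\le C\vartheta^2$ on $Q_\vartheta$, where $C$ depends only on $\Lambda$. Fix $\vartheta\le\frac14$ with $C\vartheta\le\frac14$. If no $\epsilon_0$ worked, a sequence of counterexamples would contradict the claim, because we could take $A_k'=A_k+\epsilon_kDu(0,0)$ for large $k$.

To prove the claim, make a fixed linear change of the variable $x$ so that \eqref{equation:limit} is the heat equation, and call the new domain $Q$. Pass to a subsequence for which the closures of the graphs of $u_k$ converge in the Hausdorff distance to a set $\mathcal G\subset\overline Q\times\R^2$. For a continuous function $\Psi$ on $\R^2$, define
\[
\Psi^*(z)=\max\{\Psi(\xi):(z,\xi)\in\mathcal G\}.
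\]
This function is upper semicontinuous. We have $\limsup\Psi(u_k(z_k))\le\Psi^*(z)$ whenever $z_k\to z$, and for each $z$ there is a sequence $z_k\to z$ with $\Psi(u_k(z_k))\to\Psi^*(z)$. We use
\[
\Psi(\xi)=e\cdot\xi+\sigma|\xi|^2,\qquad v_k=\Psi(u_k),
\]
where $e$ is a unit vector and $\sigma\in(0,1]$. Then $|v_k|\le2$, and
\begin{equation}
\label{equation:v}
\mathcal L_kv_k\le-2\sigma\gamma_k^{ij}\,\partial_iu_k\cdot\partial_ju_k+C\epsilon_k.
\end{equation}

\emph{Step 1: the equation at contact points.} Suppose that at some point
\[
Dv_k=DP,\qquad D^2v_k\le D^2P,\qquad\partial_tv_k\ge\partial_tP,
\]
where $|DP|+|D^2P|+|\partial_tP|\le N$. Then $\mathcal L_kv_k\ge\mathcal L_kP\ge-CN$ there. By \eqref{equation:v},
\[
\gamma_k^{ij}\,\partial_i(w_k-A_kx)\cdot\partial_j(w_k-A_kx)\le C_{N,\sigma}\,\epsilon_k^2.
\]
The left-hand side is the squared norm of the restriction of $dy-A_k\,dx$ to the tangent plane of the graph. Hence this plane converges to the graph of $A$. Using \eqref{equation:v} once more, we conclude that
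\begin{equation}
\label{equation:contact}
\gamma_k^{ij}=\delta^{ij}+o(1),\qquad
\partial_tv_k\le\gamma_k^{ij}\partial_i\partial_jv_k+o(1)
\end{equation}
at the contact point. For fixed $N$ and $\sigma$, the errors tend to zero uniformly over all such points.

If $\Psi^*-P$ has a strict local maximum for a smooth function $P$, then $v_k-P$ has local maxima converging to it. Thus \eqref{equation:contact} shows that $\Psi^*$ is a viscosity subsolution of the heat equation.

\emph{Step 2: $v_k\to\Psi^*$ in $L^1_{\mathrm{loc}}$.} We use the parabolic contact map of Tso \cite{Tso85}; compare \cite{Yu13}. Fix a closed cylinder $Q'\subset Q$, a level $\lambda\in[-2,2]$, a number $\nu\in(0,1)$, and a large number $a$. For $(y,\tau)\in Q'$, consider
\[
P_{y,\tau}(x,t)=\lambda+\frac a2|x-y|^2+a(\tau-t)
\]
on the cylinder
\[
\overline B_{4/\sqrt a}(y)\times\Bigl[\tau-\frac5a,\tau+\frac\nu a\Bigr].
\]
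These cylinders lie in a neighborhood $Q'_a\Subset Q$ of $Q'$ that shrinks to $Q'$ as $a\to\infty$. On their bottoms and sides, $P_{y,\tau}>2\ge v_k$.

Let $T_k\subset Q'_a$ be the compact set of points at which, for some $(y,\tau)\in Q'$, we have $v_k=P_{y,\tau}$, while $v_k\le P_{y,\tau}$ in the corresponding cylinder up to that time. On $T_k$ we have $v_k\ge\lambda-\nu$, and Step~1 applies with $N$ depending only on $a$. The contact point determines $(y,\tau)$ through the smooth map
\[
\Theta_k(x,t)=\Bigl(x-\frac{Dv_k}a,\ t+\frac{v_k-\lambda}a-\frac{|Dv_k|^2}{2a^2}\Bigr).
\]
A row operation shows that its Jacobian determinant is $m\det S$, where
\[
S=I-\frac{D^2v_k}a,\qquad m=1+\frac{\partial_tv_k}a.
\]
On $T_k$, we have $S\ge0$ and $m\ge0$. By \eqref{equation:contact}, we also have $m+\gamma_k^{ij}S_{ij}\le3+o(1)$. The inequality of arithmetic and geometric means gives $m\det S\le1+o(1)$. Therefore,
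\[
|\Theta_k(T_k)|\le(1+o(1))|T_k|.
\]

If $(y,\tau)\in Q'$ and $\Psi^*(y,\tau)>\lambda$, then for every large $k$ the function $v_k$ exceeds $P_{y,\tau}$ somewhere in its cylinder. There is then a first point of contact, so $(y,\tau)\in\Theta_k(T_k)$. By Fatou's lemma,
\[
\liminf_{k\to\infty}\bigl|\{v_k\ge\lambda-\nu\}\cap Q'_a\bigr|
\ge\bigl|\{\Psi^*>\lambda\}\cap Q'\bigr|.
\]
Let $a\to\infty$, integrate in $\lambda$ using Fatou's lemma again, and let $\nu\to0$. This yields
\[
\liminf_{k\to\infty}\int_{Q'}v_k\ge\int_{Q'}\Psi^*.
\]
Since $\limsup v_k\le\Psi^*$ pointwise and the functions are bounded, $v_k\to\Psi^*$ in $L^1(Q')$.

\emph{Step 3: uniform convergence.} Subtracting the conclusions of Step~2 for $e$ and $-e$, we see that $u_k$ converges in $L^1_{\mathrm{loc}}$ to a map $u$. Hence $\Psi^*=\Psi(u)$ almost everywhere. As $\sigma\to0$, the functions $\Psi^*$ converge uniformly to
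\[
u_e^*(z)=\max\{e\cdot\xi:(z,\xi)\in\mathcal G\}.
\]
Thus $u_e^*$ is a viscosity subsolution of the heat equation and equals $e\cdot u$ almost everywhere.

A bounded viscosity subsolution of the heat equation is a distributional subsolution and satisfies the mean value inequality on heat balls at every point. Applying the first fact to $\pm e$ shows that $u$ is, after a change on a null set, a smooth solution. The second fact then gives $u_e^*\le e\cdot u$ everywhere, for every $e$. It follows that $\mathcal G$ coincides over $Q$ with the graph of $u$. So $u_k\to u$ locally uniformly, which proves the claim and the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{proposition:gradient}}

Apply Lemma~\ref{lem:barrier} on a compact neighborhood of $Z$ in $U$. This gives the first estimate.

Fix $x_0\in Z$ and put $r=\sqrt t$. Take normal coordinates centered at $x_0$ and at $f_t(x_0)$, and rescale the flow parabolically by $r^{-1}$ about time $t$. We obtain a solution $w$ on $Q_1$ with $w(0,0)=0$. Let $A_0$ be the differential of $\varphi$ at $x_0$ in these coordinates, and let $\Lambda=\sup|d\varphi|+2$. By Lemma~\ref{lem:barrier} and Taylor's theorem,
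\[
|w-A_0x|\le\epsilon\quad\text{on }Q_1,\qquad\epsilon=C\Bigl(\frac\delta r+r\Bigr).
\]
The rescaled Christoffel symbols are $O(r^2)$ on $B_{\Lambda+3}$, so they are at most $\epsilon^2$ if $C$ is large.

If $c$ is small, Lemma~\ref{lem:flatness} applies. After a further rescaling by $\vartheta^{-1}$, its hypotheses hold with $\epsilon/2$ in place of $\epsilon$, since the Christoffel symbols are multiplied by $\vartheta\le\frac14$. By iteration, we find linear maps $A_j$ with
\[
|A_{j+1}-A_j|\le C2^{-j}\epsilon,\qquad
|w-A_jx|\le2^{-j}\vartheta^j\epsilon\quad\text{on }Q_{\vartheta^j}.
\]
The first inequality keeps $|A_j|\le\Lambda$ throughout. The second shows that $A_j\to Dw(0,0)$. Hence $|Dw(0,0)-A_0|\le C\epsilon$, and the proposition follows.\qed

\section{Lower semicontinuity}
\label{section:semicontinuity}

We now prove Theorem~\ref{theorem:main}. A change of Riemannian metric changes $d_0$ by a bounded factor, so we are free to use metrics of constant curvature.

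\subsection{Closed surfaces}

It suffices to prove \eqref{equation:rate}. Let $\delta=d_0(\varphi,\psi)>0$. We may assume that $\|\psi\|\le\|\varphi\|$. After increasing $C_\varphi$, we may also assume that $\delta$ is smaller than any given constant depending only on $\Sigma$.

Put $\chi=\psi\circ\varphi^{-1}$. Then $d_0(\chi,\id)=\delta$, and $d_{\mathrm H}(\varphi^{-1},\chi)=\|\psi\|$. Apply Proposition~\ref{proposition:gradient} to $f_0=\chi$, with the identity as reference map and with $U=Z=\Sigma$. Take $t=L\delta^2$, where $L$ is a large constant depending only on $\Sigma$. For small $\delta$, we obtain $\Phi_t\chi\in\mathcal U$ and $d_0(\Phi_t\chi,\id)\le C\delta$. Lemma~\ref{lem:small} gives
\[
\|\Phi_t\chi\|\le C\delta.
\]
By the triangle inequality and Corollary~\ref{corollary:speed},
\begin{align*}
\|\varphi\|=\|\varphi^{-1}\|
&\le d_{\mathrm H}(\varphi^{-1},\Phi_t(\varphi^{-1}))+d_{\mathrm H}(\Phi_t(\varphi^{-1}),\Phi_t\chi)+\|\Phi_t\chi\|\\
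&\le C_\varphi t+e^{\kappa t}\|\psi\|+C\delta.
\end{align*}
Since $(e^{\kappa t}-1)\|\psi\|\le Ct\|\varphi\|$ and $t=L\delta^2$, this proves \eqref{equation:rate}.

\subsection{Surfaces with boundary}

The flow does not preserve supports, so we must cut it off. Extend $\omega$ to a closed surface $\hat\Sigma\supset\Sigma$, and give $\hat\Sigma$ a metric of constant curvature $\kappa$ with this area form. A subscript on the norm will indicate the domain in which Hamiltonians are supported.

Choose a primitive of $\omega$ near $\Sigma$ whose restriction to $\partial\Sigma$ is positive. Its $\omega$-dual vector field points outward along $\partial\Sigma$, and its flow $\ell_\tau$ satisfies $\ell_\tau^*\omega=e^\tau\omega$ on $\Sigma$ for small $\tau\ge0$. The domains $\Sigma_\tau=\ell_\tau(\Sigma)$ are strictly increasing. By scaling,
\[
\|\ell_\tau^{-1}\circ\varphi\circ\ell_\tau\|_\Sigma=e^{-\tau}\|\varphi\|_{\Sigma_\tau}.
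\]
As $\tau\to0$, the left-hand side tends to $\|\varphi\|_\Sigma$ by Lemma~\ref{lem:small}. It is therefore enough to prove the following for each fixed small $\tau>0$: if $\varphi_k\to\varphi$ uniformly and $\|\varphi_k\|_\Sigma<E$ for all $k$, then
\begin{equation}
\label{equation:goal}
\|\varphi\|_{\Sigma_\tau}\le E.
\end{equation}

Choose Hamiltonian paths $\varphi_k^s$ in $\Ham(\Sigma)$ from $\id$ to $\varphi_k$, of length less than $E$, with generators $K^s_k$. Extend them to $\hat\Sigma$, and put
\[
t_k=d_0(\varphi_k,\varphi)+\frac1k,\qquad\psi^s_k=\Phi_{t_k}(\varphi^s_k).
\]
By Proposition~\ref{proposition:heat}, the path $\psi_k^s$ starts at the identity and is generated by the solution $h_k^s$ of \eqref{equation:heat} at time $t_k$. Since $d_0(\varphi_k,\varphi)/\sqrt{t_k}\to0$, Proposition~\ref{proposition:gradient} shows that
\begin{equation}
\label{equation:endpoint}
\psi^1_k\to\varphi\quad\text{in }C^1(\hat\Sigma).
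\end{equation}

Let $Z=\hat\Sigma\setminus\operatorname{int}\Sigma_{\tau/4}$ and $Z'=\hat\Sigma\setminus\operatorname{int}\Sigma_{\tau/3}$. All the maps $\varphi_k^s$ equal the identity on $U=\hat\Sigma\setminus\Sigma$. Proposition~\ref{proposition:gradient} with $\delta=0$ gives
\begin{equation}
\label{equation:outside}
\psi^s_k\to\id\quad\text{in }C^1(Z),\text{ uniformly in }s.
\end{equation}

The generators are also small there. Choose a smooth function $\zeta\ge0$ of the first variable with $\zeta=0$ on $Z$ and $\zeta\ge1$ on $\Sigma$. By \eqref{equation:ambient}, the function $\zeta+Ct$ is a supersolution of the heat equation on every $\Gamma_t$. Since $|K^s_k|\le\zeta\osc K^s_k$ on the initial graph, the maximum principle gives
\begin{equation}
\label{equation:h.outside}
|h^s_k|\le Ct_k\osc K^s_k
\end{equation}
on the part of the graph of $\psi_k^s$ parametrized by $Z$.

By \eqref{equation:outside}, for large $k$ this part contains, in the Weinstein chart, the graph of a closed form $\beta_k^s$ over $Z'$. Moreover, $\beta_k^s\to0$ in $C^1$, uniformly in $s$. Use $\pi$ to regard $h^s_k$ as a function on $Z'$, and define
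\[
P^s_k=\int_0^sh^{s'}_k\,ds'.
\]
Equations \eqref{equation:generator} and \eqref{equation:HJ} show that $dP^s_k=\beta^s_k$. By \eqref{equation:h.outside}, $|P^s_k|\le Ct_kE$. Hence $P_k^s\to0$ in $C^2(Z')$, uniformly in $s$.

Fix a smooth function $\chi:\hat\Sigma\to[0,1]$ that equals $1$ on $\Sigma_{\tau/2}$ and is supported in the interior of $\Sigma_\tau$. In the graph of $\psi^s_k$, replace the graph of $dP^s_k$ over $Z'$ by the graph of $d(\chi P^s_k)$. The two agree near $\partial Z'$, and the new piece is $C^1$ close to the diagonal. We obtain a smooth family of Lagrangian surfaces on which both projections to $\hat\Sigma$ are local diffeomorphisms of degree one. These surfaces are thus the graphs of area-preserving diffeomorphisms $\bar\psi^s_k$, with $\bar\psi_k^0=\id$.

By \eqref{equation:HJ}, the path $\bar\psi^s_k$ is Hamiltonian. Its generator is $\chi h^s_k$ on the new piece and $h^s_k$ on the rest, so it is supported in the interior of $\Sigma_\tau$. The interval $[\min K^s_k,\max K^s_k]$ contains $0$. Therefore the generator still satisfies the bounds \eqref{equation:max}, and
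\[
\|\bar\psi^1_k\|_{\Sigma_\tau}\le e^{\kappa t_k}E.
\]
Finally, $\bar\psi^1_k\to\varphi$ in $C^1$. This follows from \eqref{equation:endpoint}, because the new piece converges to the diagonal and $\varphi=\id$ on $Z$. Applying Lemma~\ref{lem:small} in $\Sigma_\tau$, we obtain \eqref{equation:goal}. Theorem~\ref{theorem:main} is proved.\qed

\subsection{Proof of Corollary~\ref{corollary:topological}}

An area-preserving homeomorphism $f$ of a compact surface, equal to the identity near the boundary, is a uniform limit of area-preserving diffeomorphisms $f_k$ with the same property \cites{Oh06,Sik07}. If $\psi=f\circ\varphi\circ f^{-1}$, then $f_k\circ\varphi\circ f_k^{-1}\to\psi$ uniformly, and all these maps have norm $\|\varphi\|$. Theorem~\ref{theorem:main} gives $\|\psi\|\le\|\varphi\|$. Exchanging $\varphi$ and $\psi$ proves (i).

In (ii), there are by definition smooth Hamiltonians $K^s_k$ with $\int_0^1\osc(K^s_k-K^s)\,ds\to0$ whose time-one maps converge uniformly to $\varphi$. So (ii) follows directly from Theorem~\ref{theorem:main}.

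For (iii), apply the theorem to $\varphi_k\circ\varphi_j^{-1}$ with $j$ fixed. This gives
\[
d_{\mathrm H}(\varphi_j,\varphi)\le\liminf_{k\to\infty}d_{\mathrm H}(\varphi_j,\varphi_k),
\]
and the right-hand side tends to zero as $j\to\infty$.\qed

\subsection{Proof of Corollary~\ref{corollary:simple}}

As in \cite{CHS24a}, we show that the homeomorphisms of finite energy form a proper normal subgroup. Let $D$ be the closed disk, and let $\mathcal H$ be the group in the statement. Every compactly supported area-preserving diffeomorphism of the open disk is Hamiltonian. By \cites{Oh06,Sik07}, the quantity \eqref{equation:relaxed} is thus defined on $\mathcal H$, with values in $[0,\infty]$. It is subadditive and invariant under inversion and conjugation. Hence
\[
\mathcal N=\{\varphi\in\mathcal H:\|\varphi\|_0<\infty\}
\]
is a normal subgroup containing $\Ham(D)$.

The Calabi homomorphism
\[
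\operatorname{Cal}(\varphi)=\frac1{\operatorname{area}(D)}\int_0^1\int_DK^s\,\omega\,ds
\]
is well defined on $\Ham(D)$ and satisfies $|\operatorname{Cal}(\varphi)|\le\|\varphi\|$. We inductively choose disjoint disks $D_n$ converging to the center of $D$, and maps $\psi_n\in\Ham(D)$ supported in $D_n$ with $\operatorname{Cal}(\psi_n)=1$. The product $\varphi_n=\psi_1\circ\dots\circ\psi_n$ has norm at least $n$. By Theorem~\ref{theorem:main}, there is $\delta_n>0$ such that every element of $\Ham(D)$ within uniform distance $\delta_n$ of $\varphi_n$ has norm at least $n-1$. We choose all subsequent disks to have diameter less than $\delta_n/2$.

The infinite product $\varphi$ belongs to $\mathcal H$, and $d_0(\varphi,\varphi_n)\le\delta_n/2$. Therefore $\|\varphi\|_0\ge n-1$ for every $n$, and $\mathcal N\ne\mathcal H$.\qed

\section{Contractibility of Hofer balls}
\label{section:balls}

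In this section, $\Sigma$ is closed and has constant curvature $\kappa\le0$. By bi-invariance, it suffices to prove Theorem~\ref{theorem:balls} for the balls $\mathcal B_R=\{\|\varphi\|<R\}$. Corollary~\ref{corollary:speed} shows that $\Phi_t(\mathcal B_R)\subset\mathcal B_R$.

\begin{lemma}
\label{lem:limit}
For every $\varphi\in\Ham(\Sigma)$, we have $\Phi_t\varphi\to\id$ smoothly as $t\to\infty$.
\end{lemma}

\begin{proof}
By Theorem~\ref{theorem:flow}, the limit exists, is isotopic to the identity, and has a minimal Lagrangian graph. If $\kappa<0$, such a map is unique in its isotopy class \cite{Sch93}, so it is the identity. If $\kappa=0$, the graph is totally geodesic, and the limit is a translation of the torus. The mean displacement of a lift of a Hamiltonian diffeomorphism to $\R^2$ is a lattice vector. This property passes to the limit, so the translation is trivial.
\end{proof}

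\subsection{The topology of $d_{\mathrm H}$}

Set $\Phi_\infty\varphi=\id$. By Corollary~\ref{corollary:speed} and Lemmas~\ref{lem:small} and~\ref{lem:limit}, the curve $t\mapsto\Phi_t\varphi$ is $d_{\mathrm H}$-continuous on $[0,\infty]$ for each $\varphi$. Moreover,
\[
d_{\mathrm H}(\Phi_{t'}\psi,\Phi_t\varphi)\le d_{\mathrm H}(\psi,\varphi)+d_{\mathrm H}(\Phi_{t'}\varphi,\Phi_t\varphi).
\]
Thus $\Phi:[0,\infty]\times\mathcal B_R\to\mathcal B_R$ is a continuous contraction.

\subsection{The $C^\infty$ topology}

Shrink the neighborhood $\mathcal U$ in Lemma~\ref{lem:small} so that $\osc P<R$ for all its elements. By Proposition~\ref{proposition:gradient}, there are $t_1,\delta>0$ such that $\Phi_{t_1}\psi\in\mathcal U$ whenever $\psi\in\Ham(\Sigma)$ and $d_0(\psi,\id)<\delta$.

Since $\kappa\le0$, the function $\operatorname{dist}(x,y)^2$ is convex near the diagonal. If $\delta$ is small, then \eqref{equation:ambient} and the maximum principle show that the condition $d_0(\psi,\id)<\delta$ is preserved by the flow. This condition is open, and by Lemma~\ref{lem:limit} every trajectory eventually satisfies it. Hence each $\varphi\in\mathcal B_R$ has a $C^\infty$ neighborhood that $\Phi_t$ maps into $\mathcal U$ for all sufficiently large $t$. A partition of unity gives a continuous function $T:\mathcal B_R\to[0,\infty)$ with $\Phi_{T(\varphi)}\varphi\in\mathcal U$.

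We first deform $\varphi$ along $\Phi_{sT(\varphi)}\varphi$, $s\in[0,1]$. The graph of the endpoint is the graph of a form $dP$ that depends continuously on $\varphi$. We then deform it to the identity along the graphs of $(1-s)\,dP$. The first homotopy stays in $\mathcal B_R$ by Corollary~\ref{corollary:speed}, and the second does because $\osc P<R$. This proves Theorem~\ref{theorem:balls}.\qed

\newcommand{\cites}[1]{\cite{#1}}
\end{document}
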